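# Weak-Disorder Expansions for the One-Dimensional Anderson Model: Anomalies and Divergence

Claude

*Autonomous unpublished manuscript*

**Abstract.** At weak disorder, the Lyapunov exponent of the one-dimensional Anderson model is computed from a power series in the coupling constant. This series fails at the band centre, and Derrida and Gardner conjectured in 1984 that a similar anomaly occurs at every energy $2\cos(\pi p/q)$. We prove the conjecture, for both the Lyapunov exponent and the integrated density of states, for every non-constant i.i.d. potential with $\mathbb E\exp(|V|^{1+\epsilon})<\infty$. This includes all bounded and all Gaussian potentials. We also determine the shape of the anomaly. For $q\ge3$, its order is $2q-2$ when the $q$-th cumulant is non-zero, $2q$ for symmetric Bernoulli and uniform potentials with odd $q$, and $4q-6$ for Gaussian potentials. Finally, we show that the weak-disorder series diverges at almost every energy in the band.

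## 1 Introduction

Waves in a one-dimensional random medium are exponentially localized, however weak the disorder. The standard model is the Anderson operator on $\ell^2(\mathbb Z)$,
$$(H\psi)_n=\psi_{n+1}+\psi_{n-1}+\lambda V_n\psi_n .$$
Here the $V_n$ are independent copies of a real random variable $V$ with mean zero and variance $\sigma^2>0$, and $\lambda$ is the coupling constant. We study the Lyapunov exponent $\gamma(E,\lambda)$, which is the inverse localization length, and the integrated density of states $N(E,\lambda)$.

For an energy $E=2\cos k$ inside the band, perturbation theory gives
$$\gamma(E,\lambda)=\frac{\sigma^2\lambda^2}{8\sin^2k}+\cdots .$$
Kappus and Wegner (1981) found that even this leading term is wrong at $E=0$. Derrida and Gardner (1984) found a weaker anomaly at $E=2\cos(\pi/3)$, and conjectured that there is one at every energy $2\cos(\pi p/q)$.

The conjecture is suggested by the denominators $1-e^{-2imk}$ that occur in the expansion. Two things must be ruled out to prove it. First, the numerator may vanish together with the denominator. Second, a singularity of the invariant measure may cancel when it is integrated to give $\gamma$. The first effect does occur, as the following consequence of our results shows.

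**Example 1.** Let $E=\sqrt2+x\lambda^2$ with $x$ bounded. If $V=\pm1$ with equal probabilities, then $\gamma$ differs from a real-analytic function of $(E,\lambda)$ by
$$-\frac{3\lambda^6}{64(18+x^2)}+O(\lambda^7).$$
If $V$ is standard Gaussian, there is no such term at order six or eight. The corresponding difference is
$$-\frac{243\lambda^{10}}{256(18+x^2)}+O(\lambda^{11}).$$

Thus the order of an anomaly depends on the law of $V$, and a proof must follow the expansion to all orders. We write the equations for the invariant measure as a symmetric linear system. By the symmetry, the first resonant coefficients enter $\gamma$ through their squares, with distinct denominators, so they cannot cancel. It remains to find one non-zero resonant coefficient, which we do by passing from moments to cumulants.

### 1.1 Main contributions

Our results concern the existence of the anomalies, their order, and their effect on the convergence of the series. Table 1 compares them with earlier work.

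**Table 1.** Results on anomalies inside the band.

| | Energies | Method | Result |
|---|---|---|---|
| Derrida and Gardner (1984) | $q=2,3$ | formal | anomaly of $\gamma$ |
| Bovier and Klein (1988) | all $q$ | formal | modified expansion; anomaly of the invariant measure placed at order $q-2$ |
| Campanino and Klein (1990) | all $q$ | rigorous | asymptotic series in $\lambda$ at the rational energy |
| **This paper** | all $q\ge3$ | rigorous | non-zero anomaly of $\gamma$ and $N$, with its order and shape |

First, we prove that $\gamma$ and $N$ are anomalous at every rational energy with $q\ge3$ (Theorem 1). The remaining case $q=2$ is the Kappus–Wegner anomaly. The law of $V$ may be singular.

Second, we compute the order and amplitude of the anomaly from the cumulants of $V$ (Theorem 2). This covers symmetric Bernoulli and uniform potentials at all these energies.

Third, we treat Gaussian potentials, whose higher cumulants vanish (Theorem 3). The amplitude is then governed by an algebraic number, which we show is non-zero.

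Finally, we prove that the weak-disorder series of $\gamma$ and $N$ have radius of convergence zero at almost every energy (Theorem 4).

### 1.2 Related Work

The band-centre anomaly is well understood; see Kappus and Wegner (1981), Campanino and Klein (1990) and Schulz-Baldes (2007). Anomalies at other rational energies were pointed out by Lambert (1984) as well as by Derrida and Gardner (1984). Bovier and Klein (1988) constructed a modified formal expansion with finite coefficients near these energies. Campanino and Klein (1990) justified such expansions under assumptions on the single-site law. Sadel and Schulz-Baldes (2010) developed a general perturbation theory for the invariant measures. For Gaussian disorder, Kravtsov and Yudson (2008, 2011) studied anomalies of eigenfunction statistics by transfer-matrix methods. To our knowledge, no earlier work proves that the anomalous term of $\gamma$ is non-zero for general $q$, or that the series diverges inside the band.

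Several of our tools are classical. The expansion through the Riccati variable follows Derrida and Gardner (1984). Our use of symmetry is a form of Wigner's $2n+1$ rule. Galois conjugation is a known way to show that resonant coefficients of analytic maps do not vanish; see Berretti, Marmi and Sauzin (2000) for such coefficients. Potential theory has been used to prove divergence in other small-denominator problems, for example by Pérez-Marco (2003).

### 1.3 Notation

All moments $\mu_j=\mathbb EV^j$ are assumed finite. We write $\chi(x)=\sum_j\mu_jx^j/j!$ and define the cumulants by $\log\chi(x)=\sum_j\kappa_jx^j/j!$. Bold letters denote vectors and matrices indexed by $1,2,\dots$, and $\mathbf u\cdot\mathbf v=\sum_mu_mv_m$, without complex conjugation. The coefficient of $x^m$ in $f$ is $[x^m]f$. Constants $c,C>0$ may depend on the law of $V$. The notation $O(\lambda^j)$ means $O(|\lambda|^j)$. For vectors it is understood entrywise, with constants depending on the entry.

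## 2 Preliminaries for the Anderson Model

### 2.1 The Complex Lyapunov Exponent

We combine the two quantities of interest into
$$w(E,\lambda)=\gamma(E,\lambda)+i\pi\big(1-N(E,\lambda)\big),$$
so that $w(2\cos k,0)=ik$ for $k\in(0,\pi)$.

For $\operatorname{Im}z>0$, the continued fraction $R=z-\lambda V_0-1/(z-\lambda V_1-\cdots)$ converges, and $\operatorname{Im}R\ge\operatorname{Im}z$. We use the standard identities
$$\mathbb E\log R=\int\log(z-E')\,dN(E',\lambda),\qquad \lim_{\eta\downarrow0}\mathbb E\log R\,\big|_{z=E+i\eta}=w(E,\lambda), \tag{1}$$
with principal logarithms. The second follows from the first by the Thouless formula and the continuity of $N$ (Carmona and Lacroix, 1990; Pastur and Figotin, 1992).

### 2.2 The Weak-Disorder Series

For $E=2\cos k$, set
$$a=e^{ik},\qquad \Delta=a-a^{-1},\qquad \omega=a^{-2},\qquad t=\lambda/\Delta .$$
Let $\mathbf D=\operatorname{diag}(1,2,\dots)$. Let $\mathbf T$ be the tridiagonal matrix with diagonal entries $2$ and off-diagonal entries $1$. For $j\ge2$, define
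$$\mathbf A_0=\operatorname{diag}\Big(\frac{\omega^{-m}-1}{m}\Big),\qquad \mathbf B_j=\frac{\mu_j}{j!}\mathbf T(\mathbf D\mathbf T)^{j-1},\qquad (\mathbf b_j)_m=\frac{\mu_j}{j}\binom jm .$$
Each $\mathbf B_j$ is symmetric, $(\mathbf B_j)_{ml}=0$ for $|m-l|>j$, and $(\mathbf B_2)_{mm}=3\sigma^2m$. Put
$$\mathbf A=\mathbf A_0-\sum_{j\ge2}t^j\mathbf B_j,\qquad \mathbf b=\sum_{j\ge2}t^j\mathbf b_j .$$

The equation $\mathbf A\mathbf d=\mathbf b$ has a unique formal solution $\mathbf d=\sum_nt^n\mathbf d^{(n)}(\omega)$. It is given by $\mathbf d^{(0)}=\mathbf d^{(1)}=0$ and
$$\mathbf A_0\mathbf d^{(n)}=\mathbf b_n+\sum_{j=2}^n\mathbf B_j\mathbf d^{(n-j)} . \tag{2}$$
The vector $\mathbf d^{(n)}$ is supported on $m\le n$. Its entries are rational in $\omega$, with poles only at roots of unity of order at most $n$. The *weak-disorder series* is
$$ik-\sum_{j\ge2}\frac{\mu_jt^j}{j}-\mathbf b\cdot\mathbf d=:ik+\sum_{n\ge2}w_n(k)\lambda^n . \tag{3}$$
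For example, $w_2=\sigma^2/(8\sin^2k)$. We record the familiar fact that this series is correct away from the rational energies.

**Proposition 1.** *If $k/\pi$ is irrational, then (3) is the asymptotic expansion of $w(2\cos k,\lambda)$ as $\lambda\to0$.*

## 3 Anomalies at Rational Energies

### 3.1 Setup and Key Quantities

Fix a reduced fraction $p/q\in(0,1)$ with $q\ge3$, and write
$$k_0=\frac{\pi p}q,\qquad E_0=2\cos k_0,\qquad \omega_0=e^{-2ik_0},\qquad \delta=k-k_0,\qquad \tau=\frac{\lambda}{2\sin k_0}.$$
Then $\omega_0$ is a primitive $q$-th root of unity. An index $m$ is *resonant* if $q\mid m$.

A function of $(E,\lambda)$ has a Taylor expansion of degree $n$ at $(E_0,0)$ if it equals a polynomial of degree at most $n$ plus $o\big((|E-E_0|+|\lambda|)^n\big)$. It has an *anomaly of order $n$* at $E_0$ if $n$ is the least degree for which this fails.

Let $\nu$ be the least $n$ for which $\mathbf d^{(n)}$ has a pole at $\omega_0$, with $\nu=\infty$ if there is none. If $\nu<\infty$, then (2) shows that $\mathbf A_0\mathbf d^{(\nu)}$ is regular at $\omega_0$. The pole is therefore simple and occurs only in resonant entries. The *amplitudes*
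$$\alpha_m=\lim_{\omega\to\omega_0}(1-\omega^m)\,d^{(\nu)}_m(\omega),\qquad q\mid m,\quad m\le\nu,$$
are not all zero. In particular $\nu\ge q$.

**Assumption 1.** $\mathbb E\exp(|V|^{1+\epsilon})<\infty$ for some $\epsilon>0$.

This holds for every sub-Gaussian law, and so for every bounded one.

### 3.2 General Potentials

**Theorem 1.** *Under Assumption 1, $\nu<\infty$ for every reduced $p/q$ with $q\ge3$. Uniformly for $(k,\lambda)$ near $(k_0,0)$ with $\lambda\neq0$,*
$$w(2\cos k,\lambda)=w_{\rm reg}(k,\lambda)-(-1)^\nu\tau^{2\nu}\sum_{q\mid m,\ m\le\nu}\frac{\alpha_m^2}{m^2\,(3\sigma^2m\tau^2+2i\delta)}+O(\lambda^{2\nu-1}), \tag{4}$$
*where $w_{\rm reg}$ is a polynomial in $\lambda$ with coefficients analytic at $k_0$. Both $\gamma$ and $N$ have an anomaly of order $2\nu-2$ at $E_0$.*

The middle term in (4) is $\lambda^{2\nu-2}$ times a non-zero rational function of $\delta/\lambda^2$ that vanishes at infinity. Every anomaly therefore occupies an energy window of width of order $\lambda^2$, as the known ones at $E=0$ and $E=\pm1$ do.

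### 3.3 Exact Order: Non-Gaussian Potentials

The next result does not need Assumption 1.

**Theorem 2.** *In each of the following cases, the conclusions of Theorem 1 hold at $p/q$.*

1. *If $\kappa_m\ne0$ for some multiple $m$ of $q$, then $\nu\le m$.*
2. *If $\kappa_q\ne0$, then $\nu=q$ and $\alpha_q=\kappa_q$.*
3. *If $\kappa_q=0$ and $\kappa_{q+1}\neq0$, then $\nu=q+1$ and*
$$\alpha_q=q\kappa_{q+1}+\frac{(-1)^pq\sin k_0}{2i}\sum_{j=2}^{q-1}\binom{q-1}{j-1}\frac{\kappa_j\,\kappa_{q+1-j}}{\sin(jk_0)\sin((q+1-j)k_0)} . \tag{5}$$

For the symmetric Bernoulli and uniform laws, the odd cumulants vanish and the even ones are non-zero multiples of Bernoulli numbers. The anomaly then has order $2q-2$ for even $q$ and order $2q$ for odd $q$.

Part 1 also covers every non-Gaussian infinitely divisible law with finite moments, since its even cumulants are positive. The only laws with finite moments that we leave undecided violate Assumption 1 and satisfy $\kappa_{q+1}=\kappa_q=\kappa_{2q}=\cdots=0$. An example is $\chi(x)=\cosh x/\cos x$ with $q=4$.

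**Connection with Bovier and Klein (1988).** Their formal analysis places the anomaly of the invariant measure at order $q-2$. By (13) below, the resonant moments deviate from their regular part at order $\nu-2$. The order $q-2$ thus occurs exactly when $\kappa_q\ne0$.

### 3.4 Exact Order: Gaussian Potentials

Write $[j]=\sin(jk)/\sin k$. Define $\eta_0=1$ and
$$\eta_j=\frac1{[j][j+1]}\sum_{j_1+j_2+j_3=j-1}\eta_{j_1}\eta_{j_2}\eta_{j_3},\qquad \beta_q(k)=\sum_{j_1+j_2+j_3=q-2}\eta_{j_1}\eta_{j_2}\eta_{j_3}. \tag{6}$$

**Theorem 3.** *If $V$ is Gaussian, then $\nu=2q-2$ and*
$$\alpha_q=\frac{(q-1)!\,\sigma^{2q-2}\,\beta_q(k_0)}{(-2i\sin k_0)^{q-2}}\neq0 .$$
*The anomaly of $\gamma$ and $N$ has order $4q-6$.*

Here, as in Theorem 2(2), $\alpha_q^2$ is real, so the anomaly of $\gamma$ is a single Lorentzian line.

**Connection with Kravtsov and Yudson (2008).** They argued that Gaussian eigenfunction statistics are anomalous at order $q-2$ in the disorder parameter. Taking that parameter to be the variance $\sigma^2\lambda^2$, this agrees with $\nu-2=2q-4$. Theorem 3 proves that the resonant coefficient never vanishes and gives its effect on $\gamma$.

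## 4 Divergence of the Weak-Disorder Series

By Proposition 1, the series (3) is asymptotic whenever $k/\pi$ is irrational. At a typical energy, the nearby anomalies prevent it from converging.

**Theorem 4.** *Under Assumption 1, for almost every $k\in(0,\pi)$,*
$$\limsup_{n\to\infty}|\operatorname{Re}w_n(k)|^{1/n}=\limsup_{n\to\infty}|\operatorname{Im}w_n(k)|^{1/n}=\infty .$$
*Hence, for almost every $E\in(-2,2)$, neither $\gamma(E,\cdot)$ nor $N(E,\cdot)$ is analytic at $\lambda=0$.*

The proof uses the factorial growth of the amplitudes in $q$. It does not decide convergence at any prescribed energy.

## 5 Worked Examples

For small $q$, the amplitudes can be checked directly against the recursion (2).

Let $k_0=\pi/3$ and $\mu_3=0$. Then
$$(\mathbf A_0\mathbf d^{(4)})_3=\mu_4+\sigma^4\Big(\frac{\omega}{1-\omega}+\frac{5\omega^2}{1-\omega^2}\Big),$$
which equals $\kappa_4+2i\sigma^4/\sqrt3$ at $\omega_0$. Hence $\alpha_3=3\kappa_4+2\sqrt3\,i\sigma^4$, in agreement with (5) and Theorem 3.

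Let $k_0=\pi/4$ and let $V$ be standard Gaussian. At $\omega_0$, the fourth entries of $\mathbf b_6$, $\mathbf B_2\mathbf d^{(4)}$ and $\mathbf B_4\mathbf d^{(2)}$ are $75/2$, $(57+30i)/4$ and $-(225+30i)/4$. Their sum is $-9/2$, so $\alpha_4=-18$. Theorem 3 gives the same value, since $\beta_4(\pi/4)=6$. Inserting this value, and $\alpha_4=\kappa_4=-2$ for $V=\pm1$, into (4) gives Example 1.

## References

Berretti, A., Marmi, S. and Sauzin, D. (2000). Limit at resonances of linearizations of some complex analytic dynamical systems. *Ergodic Theory Dynam. Systems* 20, 963–990.

Bovier, A. and Klein, A. (1988). Weak disorder expansion of the invariant measure for the one-dimensional Anderson model. *J. Stat. Phys.* 51, 501–517.

Campanino, M. and Klein, A. (1990). Anomalies in the one-dimensional Anderson model at weak disorder. *Comm. Math. Phys.* 130, 441–456.

Carmona, R. and Lacroix, J. (1990). *Spectral Theory of Random Schrödinger Operators*. Birkhäuser.

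Derrida, B. and Gardner, E. (1984). Lyapounov exponent of the one dimensional Anderson model: weak disorder expansions. *J. Physique* 45, 1283–1295.

Kappus, M. and Wegner, F. (1981). Anomaly in the band centre of the one-dimensional Anderson model. *Z. Phys. B* 45, 15–21.

Koukoulopoulos, D. and Maynard, J. (2020). On the Duffin–Schaeffer conjecture. *Ann. of Math.* 192, 251–307.

Kravtsov, V. E. and Yudson, V. I. (2008). One-dimensional Anderson localization: devil's staircase of statistical anomalies. arXiv:0806.2118.

Kravtsov, V. E. and Yudson, V. I. (2011). Commensurability effects in one-dimensional Anderson localization: anomalies in eigenfunction statistics. *Ann. Physics* 326. arXiv:1011.1480.

Lambert, C. J. (1984). Anomalies in the transport properties of a disordered solid. *Phys. Rev. B* 29, 1091.

Marcinkiewicz, J. (1939). Sur une propriété de la loi de Gauss. *Math. Z.* 44, 612–618.

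Pastur, L. and Figotin, A. (1992). *Spectra of Random and Almost-Periodic Operators*. Springer.

Pérez-Marco, R. (2003). Convergence or generic divergence of the Birkhoff normal form. *Ann. of Math.* 157, 557–574.

Sadel, C. and Schulz-Baldes, H. (2010). Random Lie group actions on compact manifolds: a perturbative analysis. *Ann. Probab.* 38, 2224–2257.

Schulz-Baldes, H. (2007). Lyapunov exponents at anomalies of SL(2,R)-actions. *Oper. Theory Adv. Appl.* 174, 159–172.

---

# Supplementary Material

## A Summary

Theorem 5 derives the expansion (4) whenever $\nu$ is finite. Theorems 1–3 then reduce to statements about $\nu$ and the amplitudes, which are proved in Sections B.1–B.3. Theorem 4 is proved in Section B.4, Theorem 5 in Section B.5, and Proposition 1 in Section B.6. The lemmas stated along the way are proved in Section C. Section D contains a technical lemma on analytic functions.

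Besides (1) and classical analysis, we use two published results.

- **Marcinkiewicz (1939).** If a characteristic function is the exponential of a polynomial, then the polynomial has degree at most two.
- **Koukoulopoulos and Maynard (2020), special case.** Let $\varphi$ be Euler's function and let $\mathcal Q\subset\mathbb N$ satisfy $\sum_{q\in\mathcal Q}\varphi(q)/q^2=\infty$. Then almost every $x\in(0,1)$ satisfies $|x-p/q|\le q^{-2}$ for infinitely many reduced fractions with $q\in\mathcal Q$.

## B Proofs of Theorems and Propositions

A superscript $[K]$ denotes the truncation of a series in $t$ to powers below $K$. The first lemma connects the formal system to the Anderson model.

**Lemma 1.** *For each $k\in(0,\pi)$ and $|\lambda|\le1$ there is a vector $\mathbf c=O(1)$ such that, for every $K\ge2$,*
$$\mathbf A^{[K]}\mathbf c=\mathbf b^{[K]}+O(\lambda^K),\qquad w=ik-\sum_{2\le j<K}\frac{\mu_jt^j}j-\mathbf b^{[K]}\cdot\mathbf c+O(\lambda^K).$$
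*The estimates are uniform for $k$ in compact subsets of $(0,\pi)$.*

The second lemma rewrites the formal system in terms of cumulants. Primes denote derivatives in $x$.

**Lemma 2.** *There are formal series $W_\ell(x,s)\in x\,\mathbb C(\omega)[s][[x]]$, $\ell\ge0$, with $\partial_sW_0=0$ and*
$$\partial_sW_\ell=x\Big(W_{\ell-1}''+\sum_{j=0}^{\ell-1}W_j'W_{\ell-1-j}'\Big)\qquad(\ell\ge1), \tag{7}$$
$$W_\ell(x,0)=\mathbf 1_{\{\ell=0\}}\log\chi(x)+W_\ell(\omega x,1-\omega), \tag{8}$$
*whose coefficients $W_{\ell,m}=[x^m]W_\ell(x,0)$ have the following properties.*

*(a) If $\ell+m<\nu$, then $W_{\ell,m}$ is regular at $\omega_0$.*

*(b) If $\nu<\infty$ and $m$ is the largest index with $\alpha_m\ne0$, then $\alpha_m=\lim_{\omega\to\omega_0}m!\,(1-\omega^m)W_{\nu-m,m}$.*

We now state the general theorem.

**Theorem 5.** *Let $q\ge3$ and suppose that $\nu<\infty$. Then (4) holds, and both $\gamma$ and $N$ have an anomaly of order $2\nu-2$ at $E_0$.*

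### B.1 Proof of Theorem 1

By Theorem 5, it suffices to show that $\nu<\infty$. For Gaussian $V$ this is Theorem 3.

Suppose that $V$ is not Gaussian. By Assumption 1, $\chi(x)=\mathbb Ee^{xV}$ is entire of finite order. If it had no zero, Hadamard's theorem would make it the exponential of a polynomial, and Marcinkiewicz's theorem would make $V$ Gaussian. So $\chi$ has a zero.

Near the origin,
$$\prod_{l=0}^{q-1}\chi(\omega_0^lx)=\exp\Big(q\sum_{j\ge1}\frac{\kappa_{jq}x^{jq}}{(jq)!}\Big).$$
The left side is entire and has a zero, so it is not identically $1$. Hence some $\kappa_{jq}\ne0$, and Theorem 2(1) applies. ∎

### B.2 Proof of Theorem 2

By Theorem 5, only the claims about $\nu$ and $\alpha_q$ need proof. Equation (8) with $\ell=0$ gives
$$W_{0,m}=\frac{\kappa_m}{m!\,(1-\omega^m)}.$$
Part 1 follows from Lemma 2(a). If $\nu=q$, then Lemma 2(b) gives $\alpha_q=\kappa_q$. Since always $\nu\ge q$, this proves part 2. It also shows that $\nu>q$ when $\kappa_q=0$.

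By (7), $W_1(x,s)=W_1(x,0)+sx(W_0''+W_0'^2)$. Substituting into (8),
$$(1-\omega^q)W_{1,q}=\frac{(1-\omega)\omega^q}{(q-1)!}\bigg(\frac{\kappa_{q+1}}{1-\omega^{q+1}}+\sum_{j=2}^{q-1}\binom{q-1}{j-1}\frac{\kappa_j\kappa_{q+1-j}}{(1-\omega^j)(1-\omega^{q+1-j})}\bigg).$$
Use $1-\omega^j=2ie^{-ijk}\sin(jk)$ and $e^{iqk_0}=(-1)^p$. At $\omega_0$, the right side multiplied by $q!$ is the expression (5). Its real part is $q\kappa_{q+1}\neq0$, so $W_{1,q}$ has a pole and $\nu=q+1$. The only resonant index up to $q+1$ is $q$, so Lemma 2(b) gives part 3. ∎

### B.3 Proof of Theorem 3

**Reduction to top degree.** Here $\log\chi(x)=\sigma^2x^2/2$. We claim that $W_\ell$ has degree at most $\ell+2$ in $x$. This holds for $\ell=0$. If it holds below $\ell$, then (7) gives the bound for $W_\ell(x,s)-W_\ell(x,0)$. Then (8) gives $(1-\omega^m)W_{\ell,m}=0$ for $m>\ell+2$, which proves the claim.

Let $S(x,s)=\sum_\ell x^{\ell+2}\,[x^{\ell+2}]W_\ell(x,s)$. The term $xW_{\ell-1}''$ has degree at most $\ell$, so (7) and (8) give
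$$\partial_sS=xS'^2,\qquad S(x,0)=\sigma^2x^2/2+S(\omega x,1-\omega).$$
Put $u=S'$ and $u_0=u(\cdot,0)$. Then
$$\partial_su=u^2+2xuu',\qquad u_0(y)=\sigma^2y+\omega\,u(\omega y,1-\omega). \tag{9}$$

Since $u$ has no constant term, the equation $\partial_sx_s=-2x_su(x_s,s)$ with $x_0=x$ has a unique solution in formal series. Along it, $U=u(x_s,s)$ satisfies $\partial_sU=U^2$. Therefore
$$x_s=x\big(1-su_0(x)\big)^2,\qquad u(x_s,s)=\frac{u_0(x)}{1-su_0(x)}.$$

We now work over $\mathbb C(a)$. Set $\rho=a-\Delta u_0=a\big(1-(1-\omega)u_0\big)$ and $y=x\rho(x)^2$, so that $\omega y=x_{1-\omega}$. The second equation in (9) becomes
$$\rho(y)=E-\Delta\sigma^2y-1/\rho(x).$$
The odd series $\theta(z)=z\rho(z^2)=az+\sum_{j\ge1}\theta_jz^{2j+1}$ thus satisfies
$$\theta(\theta(z))+z=E\,\theta(z)-\Delta\sigma^2\theta(z)^3,\qquad \theta_j=-(j+1)\Delta\,W_{j-1,j+1}. \tag{10}$$

**The resonant coefficient.** There is a unique series $h(z)=\sum_{j\ge0}h_jz^{2j+1}$ with $h_0=1$ and $\theta(h(z))=h(az)$. Comparing coefficients inductively gives
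$$\theta_j=(a^{2j+1}-a)h_j+\text{a polynomial in }a,h_1,\dots,h_{j-1}. \tag{11}$$
By (10), $h(az)+h(z/a)=Eh(z)-\Delta\sigma^2h(z)^3$. Since $a^{2j+1}+a^{-2j-1}-E=\Delta^2[j][j+1]$, comparison with (6) yields
$$h_j=(-\sigma^2/\Delta)^j\eta_j .$$

The coefficients $h_1,\dots,h_{q-2}$ are regular at $k_0$, and $\eta_{q-1}=\beta_q/([q-1][q])$. Also $a^{2q-1}-a=a^q\Delta[q-1]$ and $[q]=a^q(1-\omega^q)/\Delta$. Hence (10) and (11) give
$$q\,W_{q-2,q}=\frac{\sigma^{2q-2}\beta_q(k)}{(-\Delta)^{q-2}(1-\omega^q)}+\text{a function regular at }k_0 . \tag{12}$$

**Non-vanishing.** Each $[j][j+1]$ is an odd polynomial in $E$ with integer coefficients. Therefore $\beta_q^2$ is a rational function of $E^2$ over $\mathbb Q$. For fixed $q$, the numbers $E_0^2=2+2\cos(2\pi p/q)$ are Galois conjugate, and hence so are the values $\beta_q(\pi p/q)^2$. For $p=1$, all of $[1],\dots,[q-1]$ are positive, so $\beta_q(\pi/q)>0$. Thus $\beta_q(k_0)\ne0$ for every $p$ coprime to $q$.

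By (12) and Lemma 2(a), $\nu\le2q-2$. Let $m$ be as in Lemma 2(b). Then $W_{\nu-m,m}\neq0$, so the degree bound gives $2m\le\nu+2\le2q$. Hence $m=q$ and $\nu=2q-2$. The value of $\alpha_q$ follows from (12), and the order of the anomaly from Theorem 5. ∎

### B.4 Proof of Theorem 4

Call a reduced fraction $p/q$ with $q\ge3$ *strong* if $\nu<2q$, $\alpha_q^2$ is real, and $|\alpha_q|\ge q^{q/3}$. We use three lemmas, the last two under Assumption 1.

**Lemma 3.** *If $\nu<2q$, then as $k\to k_0$,*
$$\Delta^{2\nu}w_{2\nu}=-\frac{\alpha_q^2}{2iq^2\delta}+O(1),\qquad \Delta^{2\nu+2}w_{2\nu+2}=\frac{3\sigma^2\alpha_q^2}{4q\delta^2}+O(|\delta|^{-1}).$$

**Lemma 4.** *Let $J\subset(0,\pi)$ be compact and $r_q=1/(4q^2)$. Suppose that $k_0\in J$, $q$ is large and $n\le4q$. Then $w_n$ has no pole other than $k_0$ in the complex disc $|k-k_0|\le r_q$, and $|w_n|\le q^{17q}$ on its boundary.*

**Lemma 5.** *Almost every $x\in(0,1)$ satisfies $|x-p/q|\le q^{-2}$ for infinitely many strong fractions.*

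Fix a compact interval $J\subset(0,\pi)$ and an integer $M\ge1$. For the real part, it suffices to show that
$$\mathcal S=\{k\in J\setminus\pi\mathbb Q:\ |\operatorname{Re}w_n(k)|\le M^n\text{ for all }n\}$$
has measure zero. Suppose not. By Lemma 5, $\mathcal S$ has a density point $k_*$, interior to $J$, with $|k_*-\pi p/q|\le\pi q^{-2}$ for infinitely many strong fractions.

Take such a fraction with $q$ large, and let $n=2\nu+2\le4q$. Let $F(k)=\tfrac12\big(w_n(k)+\overline{w_n(\bar k)}\big)$, the meromorphic continuation of $\operatorname{Re}w_n$, and set
$$f(z)=M^{-n}(r_qz)^2F(k_0+r_qz).$$
By Lemmas 3 and 4, $f$ is analytic on the closed unit disc and bounded there by $q^{17q}$. Since $\alpha_q^2$ and $\Delta(k_0)^2$ are real,
$$|f(0)|\ge\frac{3\sigma^2q^{2q/3}}{4q\,(2M)^{4q}}\ge q^{q/2}.$$
Moreover, $|f(z)|\le1$ whenever $z\in[-1,1]$ and $k_0+r_qz\in\mathcal S$.

Apply Lemma 6 with $\Lambda=q^{q/2}$ and $A=34$. It shows that the complement of $\mathcal S$ has measure at least $cr_q$ in $[k_0-r_q,k_0+r_q]$. This interval lies within $4q^{-2}$ of $k_*$, which contradicts the choice of $k_*$ as a density point.

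For the imaginary part, take $n=2\nu$, let $F$ continue $\operatorname{Im}w_n$, and replace $(r_qz)^2$ by $r_qz$. The last assertion of the theorem follows from Proposition 1. ∎

### B.5 Proof of Theorem 5

In this proof, $\mathbf A$ and $\mathbf b$ stand for $\mathbf A^{[2\nu]}$ and $\mathbf b^{[2\nu]}$. Estimates hold for real $(k,\lambda)$ in a neighbourhood of $(k_0,0)$ that may depend on the entry. Only finitely many entries are used in the end.

With $\mathbf c$ from Lemma 1, define
$$\mathbf P=\sum_{n<\nu}t^n\mathbf d^{(n)},\qquad \mathbf r=\mathbf b-\mathbf A\mathbf P,\qquad \mathbf v=\mathbf c-\mathbf P,\qquad \mathbf e=\mathbf A_0\mathbf d^{(\nu)} .$$
The vectors $\mathbf P$ and $\mathbf r$ are finitely supported polynomials in $\lambda$, with coefficients analytic at $k_0$. By (2) and Lemma 1,
$$\mathbf r=t^\nu\mathbf e+O(\lambda^{\nu+1}),\qquad \mathbf A\mathbf v=\mathbf r+O(\lambda^{2\nu}).$$
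The vector $\mathbf e$ is analytic at $k_0$ and supported on $m\le\nu$. For resonant $m\le\nu$, we have $e_m(\omega_0)=\alpha_m/m$.

**Solving for $\mathbf v$.** Let $L_m=(\omega^{-m}-1)/m-3\sigma^2mt^2$. For non-resonant $m$, $L_m$ is bounded away from zero. For resonant $m$,
$$L_m=L_m^0+O(\delta^2+|\delta|\lambda^2),\qquad L_m^0=3\sigma^2m\tau^2+2i\delta .$$
In that case $|L_m|\ge c(|\delta|+\lambda^2)$ and $1/L_m-1/L_m^0=O(1)$.

Suppose that $\mathbf v=O(\lambda^j)$ for some $0\le j\le\nu-2$. This holds for $j=0$. The equation for $\mathbf v$ gives
$$L_mv_m=r_m+t^2\sum_{0<|l-m|\le2}(\mathbf B_2)_{ml}v_l+O(\lambda^{j+3}).$$
For non-resonant $m$, it follows that $v_m=O(\lambda^{j+2})$. If $m$ is resonant, every $l$ in the sum is non-resonant, because $q\ge3$. Therefore $L_mv_m=r_m+O(\lambda^{j+3})$.

If $j\le\nu-3$, these two estimates give $\mathbf v=O(\lambda^{j+1})$. By induction we reach $j=\nu-2$, where they read
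$$v_m=O(\lambda^\nu)\quad(q\nmid m),\qquad v_m=\frac{t^\nu e_m}{L_m}+O(\lambda^{\nu-1})\quad(q\mid m). \tag{13}$$

**Using the symmetry.** The matrix $\mathbf A$ is symmetric and banded, and $\mathbf b=\mathbf r+\mathbf A\mathbf P$. Hence
$$\mathbf b\cdot\mathbf c=\mathbf b\cdot\mathbf P+\mathbf P\cdot\mathbf A\mathbf v+\mathbf r\cdot\mathbf v=\mathbf b\cdot\mathbf P+\mathbf P\cdot\mathbf r+\mathbf r\cdot\mathbf v+O(\lambda^{2\nu}). \tag{14}$$
The first two terms on the right are polynomials in $\lambda$ with analytic coefficients. By (13), the third is
$$\mathbf r\cdot\mathbf v=t^{2\nu}\sum_{q\mid m}\frac{e_m^2}{L_m}+O(\lambda^{2\nu-1}).$$
Now $t^{2\nu}e_m^2=(-1)^\nu\tau^{2\nu}\alpha_m^2/m^2+O(|\delta|\lambda^{2\nu})$. Inserting this and replacing $L_m$ by $L_m^0$ changes the sum by $O(\lambda^{2\nu})$. The formula for $w$ in Lemma 1 then gives (4).

**The order of the anomaly.** The middle term in (4) is $\lambda^{2\nu-2}\Phi(\delta/\lambda^2)$, where $\Phi$ is rational and vanishes at infinity. Different values of $m$ give different poles, all on the positive imaginary axis. So $\Phi$ is bounded on $\mathbb R$ and has at least one pole. The poles of $\overline{\Phi(\bar x)}$ lie in the lower half-plane, so neither $\operatorname{Re}\Phi$ nor $\operatorname{Im}\Phi$ vanishes identically on $\mathbb R$.

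We may use $\delta$ in place of $E-E_0$ as a coordinate. Since $\Phi$ is bounded, $\gamma$ has a Taylor expansion of degree $2\nu-3$. Suppose that it has one of degree $2\nu-2$. Then
$$\lambda^{2\nu-2}\operatorname{Re}\Phi(\delta/\lambda^2)=Q(\delta,\lambda)+o\big((|\delta|+|\lambda|)^{2\nu-2}\big)$$
for a polynomial $Q$ of degree at most $2\nu-2$. On each line $\delta=x\lambda$ with $x\ne0$, the left side is $O(\lambda^{2\nu-1})$. So $Q$ vanishes on these lines, and $Q=0$. Taking $\delta=x\lambda^2$ now gives $\operatorname{Re}\Phi(x)=0$ for all real $x$, a contradiction. The same argument with $\operatorname{Im}\Phi$ applies to $N$. ∎

### B.6 Proof of Proposition 1

Fix $K$ and put $\mathbf v=\mathbf c-\mathbf d^{[K]}$. By Lemma 1 and (2), $\mathbf v=O(1)$ and $\mathbf A^{[K]}\mathbf v=O(\lambda^K)$. No diagonal entry of $\mathbf A_0$ vanishes, so $\mathbf v=O(\lambda^j)$ implies $\mathbf v=O(\lambda^{\min(j+2,K)})$. Hence $\mathbf v=O(\lambda^K)$, and the formula for $w$ in Lemma 1 gives the claim. ∎

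## C Proofs of Lemmas

We use the operator $X=(1+\zeta)^2\,d/d\zeta$. In the variable $Y=\zeta/(1+\zeta)$, it equals $d/dY$. For $j\ge2$ and $m\ge1$,
$$\frac{\mu_j}{j!}X^j\zeta^m=m\Big((\mathbf b_j)_m+\sum_{l\ge1}(\mathbf B_j)_{ml}\zeta^l\Big). \tag{15}$$
Indeed, $X\zeta^m=m(\zeta^{m-1}+2\zeta^m+\zeta^{m+1})$ and $X1=0$. So, modulo constants, $X^j$ has matrix $(\mathbf D\mathbf T)^j$. The constant term of $X^j\zeta^m/j!$ is
$$[Y^j]\Big(\frac{Y}{1-Y}\Big)^m=\binom{j-1}{m-1}=\frac mj\binom jm .$$

### C.1 Proof of Lemma 1

Let $z=E+i\eta$ with $0<\eta\le1$. Write $z=a+g$ with $g=1/a$ and $|a|>1$, and define $\Delta,\omega,t$ from this $a$. Then $\operatorname{Im}a>0>\operatorname{Im}g$, and $a\to e^{ik}$ as $\eta\downarrow0$. Both $|\operatorname{Im}g|$ and $|\Delta|$ are bounded below for $k$ in a compact set.

On the upper half-plane, set $\zeta(u)=(a-u)/(u-g)$. Then
$$1+\zeta(u)=\frac{\Delta}{u-g},\qquad \zeta(z-1/u)=\omega\zeta(u),\qquad -\lambda\frac d{du}=tX .$$
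In particular, $\zeta^m$ and all its derivatives in $u$ are bounded, uniformly in $\eta$.

Write $R=R'-\lambda V_0$ with $R'=z-1/R_1$. Here $R_1$ has the law of $R$ and is independent of $V_0$. Put $c_m=\mathbb E\zeta(R')^m=\omega^m\mathbb E\zeta(R)^m$. Taylor's formula along the horizontal segment from $R'$ to $R$ gives
$$\omega^{-m}c_m=\sum_{j<K}\frac{\mu_jt^j}{j!}\,\mathbb E\,(X^j\zeta^m)(R')+O(\lambda^K).$$
By (15) and $\mu_1=0$, this is the first claimed equation.

Next, on the upper half-plane,
$$\log(a-1/u)=\log a+\log(u-g)-\log u .$$
Both sides are analytic there, have the same exponential, and agree at $u=a$. Take $u=R_1$, note that $a-1/R_1=R'-g$, and take expectations:
$$\mathbb E\log R=\log a+\mathbb E\big[\log(R-g)-\log(R'-g)\big].$$
Taylor's formula now gives
$$\mathbb E\log R=\log a-\sum_{2\le j<K}\frac{\mu_jt^j}{j}\,\mathbb E\big(1+\zeta(R')\big)^j+O(\lambda^K).$$
Expanding the powers gives the second claimed equation, with $\mathbb E\log R$ and $\log a$ in place of $w$ and $ik$.

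All error bounds are uniform in $\eta$. By a diagonal argument, let $\eta\downarrow0$ along a sequence on which every $c_m$ converges. The lemma follows from (1). ∎

### C.2 Proof of Lemma 2

Define a linear map $\langle\cdot\rangle:\mathbb C(\omega)[[\zeta]]\to\mathbb C(\omega)[[t]]$ by $\langle1\rangle=1$ and $\langle\zeta^m\rangle=\omega^{-m}d_m$. It is well defined on infinite series, because $t^m$ divides $d_m$. By (15), the equation $\mathbf A\mathbf d=\mathbf b$ says that
$$\langle f\rangle=\big\langle(\chi(tX)f)(\omega\zeta)\big\rangle \tag{16}$$
for $f=\zeta^m$. Each power of $t$ involves only finitely many coefficients of $f$, so (16) holds for every series $f$.

Let
$$G(x,s)=\Big\langle\exp\frac{xY}{1-sY}\Big\rangle .$$
Its coefficient of $t^n$ is a polynomial in $x$ and $s$, of degree at most $n$ in $x$. Also $G=1$ when $t=0$ or $x=0$. Differentiating gives $\partial_sG=xG''$.

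The substitution $\zeta\mapsto\omega\zeta$ sends $Y$ to $\omega Y/(1-(1-\omega)Y)$. So (16) with $f=e^{xY}$ gives
$$G(x,0)=\chi(tx)\,G(\omega x,1-\omega).$$
The degree bound passes to $\log G$, so we can write $\log G=\sum_{\ell\ge0}t^\ell W_\ell(tx,s)$. The two equations for $G$ then give $\partial_sW_0=0$, (7) and (8).

The number $W_{\ell,m}$ is the coefficient of $x^mt^{\ell+m}$ in $\log G(x,0)$, and
$$G(x,0)=\sum_m\frac{x^m}{m!}\langle Y^m\rangle .$$
Here $Y^m$ is $\zeta^m$ plus higher powers of $\zeta$ with integer coefficients. So the coefficients of $t^n$ in $G(x,0)$ are regular at $\omega_0$ for $n<\nu$, which proves (a).

It also follows that the coefficients of $t^\nu$ in $G(x,0)$ and $\log G(x,0)$ differ by a regular function. For $m$ as in (b), the entries $d_l^{(\nu)}$ with $l>m$ are regular. Hence $m!\,W_{\nu-m,m}-\omega^{-m}d_m^{(\nu)}$ is regular, which proves (b). ∎

### C.3 Proof of Lemma 3

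Define $\mathbf P$, $\mathbf r$ and $\mathbf e$ as in Section B.5, now with the untruncated formal series, and put $\mathbf v=\mathbf d-\mathbf P$. Then $\mathbf A\mathbf v=\mathbf r$. As in (14), $\mathbf b\cdot\mathbf d-\mathbf r\cdot\mathbf v$ has regular coefficients. The coefficients $\mathbf r^{(n)}$ of $\mathbf r$ are regular, and
$$\mathbf v^{(\nu)}=\mathbf A_0^{-1}\mathbf e,\qquad \mathbf v^{(\nu+1)}=\mathbf A_0^{-1}\mathbf r^{(\nu+1)},\qquad \mathbf v^{(\nu+2)}=\mathbf A_0^{-1}\big(\mathbf r^{(\nu+2)}+\mathbf B_2\mathbf v^{(\nu)}\big).$$

Since $\nu<2q$, the only singular entry of $\mathbf v^{(\nu)}$ is the $q$-th, which equals $\alpha_q/(2iq\delta)+O(1)$. Therefore
$$[t^{2\nu}]\,\mathbf r\cdot\mathbf v=\mathbf e\cdot\mathbf v^{(\nu)}=\frac{\alpha_q^2}{2iq^2\delta}+O(1),$$
$$[t^{2\nu+2}]\,\mathbf r\cdot\mathbf v=\mathbf v^{(\nu)}\cdot\mathbf B_2\mathbf v^{(\nu)}+O(|\delta|^{-1})=-\frac{3\sigma^2\alpha_q^2}{4q\delta^2}+O(|\delta|^{-1}).$$
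The lemma follows from (3). ∎

### C.4 Proof of Lemma 4

Let $m\le4q$. Then $mk_0$ either lies in $\pi\mathbb Z$ or is at distance at least $\pi/q$ from it, while $mr_q\le1/q$. So $\omega^{-m}-1$ has no zero in the disc other than $k_0$, and $|\omega^{-m}-1|\ge cq^{-2}$ on its boundary. This proves the claim about poles. It also bounds the relevant entries of $\mathbf A_0^{-1}$ by $Cq^3$ on the boundary.

Assumption 1 gives $|\mu_j|\le C^jj!$. For $m,j\le4q$, the $m$-th row sum of $(\mathbf D\mathbf T)^j$ is at most $(32q)^j$, and $\|\mathbf b_j\|_1\le(Cq)^j$. On the boundary, (2) therefore gives
$$\|\mathbf d^{(n)}\|_\infty\le Cq^3\Big((Cq)^n+\sum_{j=2}^n(Cq)^j\|\mathbf d^{(n-j)}\|_\infty\Big).$$
By induction, $\|\mathbf d^{(n)}\|_\infty\le(C'q^4)^n$. Since $|\Delta|$ is bounded below near $J$, we obtain $|w_n|\le(C''q^4)^n\le q^{17q}$ for large $q$. ∎

### C.5 Proof of Lemma 5

**Non-Gaussian potentials.** By Section B.1, $\chi$ has zeros. Let $x_1,\dots,x_L$ be the distinct zeros of least modulus $r$, with multiplicities $n_1,\dots,n_L$. Expanding $\chi'/\chi$ gives, for some $r'>r$,
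$$\frac{\kappa_q}{(q-1)!}=-\sum_{j=1}^Ln_jx_j^{-q}+O(r'^{-q}).$$
The Vandermonde matrix of the distinct unimodular numbers $r/x_j$ is invertible. So among any $L$ consecutive values of $q$, one satisfies $\big|\sum_jn_j(r/x_j)^q\big|\ge c$.

It follows that $\mathcal Q=\{q\ge3:|\kappa_q|\ge q^{q/3}\}$ is infinite with bounded gaps. By Theorem 2(2), every reduced fraction with denominator in $\mathcal Q$ is strong. Since $\varphi(q)\ge cq/\log\log q$, the sum $\sum_{q\in\mathcal Q}\varphi(q)/q^2$ diverges, and the Koukoulopoulos–Maynard theorem applies.

**Gaussian potentials.** Let $q$ be a large prime. By Theorem 3, $p/q$ is strong whenever $|\beta_q(\pi p/q)|\ge q^{-q/2}$. We show that this fails for few $p$.

For $1\le j<q$, the number $[j]=a^{j-1}(1-\omega^j)/(1-\omega)$ is an algebraic unit at $k_0$. So $\beta_q(k_0)^2$ is a non-zero algebraic integer. Taking its norm from $\mathbb Q(e^{2\pi i/q})$ gives
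$$\sum_{p=1}^{q-1}\log|\beta_q(\pi p/q)|\ge0 . \tag{17}$$

For an upper bound, iterate (6). This writes $\beta_q$ as a sum over the ternary trees with $q-1$ internal vertices, of which there are at most $8^q$. Each non-root internal vertex contributes the factor $1/([s][s+1])$, where $s\le q-2$ is the number of internal vertices in its subtree. Subtrees of equal size are disjoint, so at most $q/s$ vertices have size $s$.

Put $y_s=-\log|\sin(\pi sp/q)|$, so that $1/|[s]|\le e^{y_s}$. For every $T\ge0$,
$$\log^+|\beta_q(\pi p/q)|\le q\log8+2qT+\sum_{s=1}^{q-2}\frac qs\big((y_s-T)_++(y_{s+1}-T)_+\big).$$
For $1\le s<q$, the product $sp$ runs over the non-zero residues modulo $q$. Hence
$$\sum_p(y_s-T)_+\le2\sum_{j\ge1}\Big(\log\frac{q}{2j}-T\Big)_+\le qe^{-T}.$$
Taking $T=\log\log q$ gives $\sum_p\log^+|\beta_q(\pi p/q)|\le Cq^2\log\log q$. By (17), the negative parts of the logarithms satisfy the same bound. So at most $Cq\log\log q/\log q$ fractions with denominator $q$ fail to be strong.

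The sum of $\log\log q/(q\log q)$ over the primes converges. By the Borel–Cantelli lemma, almost every $x$ lies within $q^{-2}$ of only finitely many of these exceptional fractions. On the other hand, $\sum\varphi(q)/q^2$ diverges over the primes. By the Koukoulopoulos–Maynard theorem, almost every $x$ lies within $q^{-2}$ of infinitely many reduced fractions with prime denominator. ∎

## D Technical Lemmas

**Lemma 6.** *Let $A\ge1$ and $\Lambda>1$. Let $f$ be analytic on the closed unit disc, with $|f|\le\Lambda^A$ and $|f(0)|\ge\Lambda$. Then the set $\mathcal F=\{x\in[-1,1]:|f(x)|>1\}$ has measure at least $c(A)>0$, a constant depending only on $A$.*

*Proof.* The function $u=\log^+|f|/\log\Lambda$ is continuous and subharmonic, with $0\le u\le A$ and $u(0)\ge1$. It vanishes on $[-1,1]\setminus\mathcal F$.

In the upper half-disc, the harmonic measure of the circular arc at $z$ is
$$\frac2\pi\arg\frac{1+z}{1-z}\le2|z| .$$
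The harmonic measure of $\mathcal F$ is at most its value in the half-plane, which is at most $\min\{1,|\mathcal F|/(\pi\operatorname{Im}z)\}$. The lower half-disc is treated in the same way. By the maximum principle,
$$u(z)\le2A|z|+A\min\Big\{1,\frac{|\mathcal F|}{\pi|\operatorname{Im}z|}\Big\}.$$

Averaging over the circle $|z|=1/(4A)$ gives
$$1\le u(0)\le\frac12+\frac A{2\pi}\int_0^{2\pi}\min\Big\{1,\frac{4A|\mathcal F|}{\pi|\sin\vartheta|}\Big\}\,d\vartheta .$$
The integral tends to zero with $|\mathcal F|$, so $|\mathcal F|\ge c(A)$. ∎
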